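\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{cons}[thm]{Construction}

\newcommand{\W}{\mathcal{W}}
\newcommand{\Wm}{\mathcal{W}_{\min}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CFS}{\mathcal{CFS}}

\begin{document}
\title[Commensurability of graph manifolds]{On the commensurability of graph manifolds and certain right-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify graph manifolds up to commensurability. A graph manifold determines a finite weighted graph, and this graph has a unique minimal quotient, computable in polynomial time. Two oriented graph manifolds have a common finite cover if and only if their minimal quotients are proportional, and every connected minimal weighted graph occurs. We deduce the commensurability classification of graph manifold groups, and of the planar $\CFS$ right-angled Coxeter groups whose quasi-isometry classes were found by Nguyen and Tran. We also give an algorithm deciding commensurability of non-geometric $3$--manifolds, except when every piece of the geometric decomposition is arithmetic hyperbolic.
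\end{abstract}
\maketitle

\section{Introduction}

Two manifolds are \emph{commensurable} if they have homeomorphic finite covers, and two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. Commensurable groups are quasi-isometric, but for graph manifolds the two relations are far apart. Behrstock--Neumann \cite{BN08} showed that the quasi-isometry class of a graph manifold group is recorded by a minimal two-colored graph, so that all closed graph manifolds lie in a single class. Nguyen--Tran \cite{NT} carried this classification over to a family of right-angled Coxeter groups with planar defining graphs. In this paper we solve the finer problem, classification up to commensurability, for both families. We then turn to manifolds with hyperbolic pieces.

\subsection{Graph manifolds}

The commensurability problem for graph manifolds was studied by Neumann \cite{Neu97}. He found invariants built from Euler characteristics, Euler numbers and intersection numbers of fibers, and treated small decomposition graphs. Wang--Wu \cite{WW} and Yu--Wang \cite{YW} proved that the degree of a covering between graph manifolds is determined by the two manifolds. Casals-Ruiz--Kazachkov--Zakharov \cite{CKZ1,CKZ2} used systems of linear equations to classify the right-angled Artin groups of paths and of trees of diameter $4$, which are graph manifold groups. To our knowledge, neither a complete invariant nor a decision procedure has been available for graph manifolds in general.

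Every graph manifold has a finite cover $M$ that is \emph{standard}: it is oriented and each piece is a product $M_v=\Sigma_v\times S^1$, with $\Sigma_v$ of positive genus. Put $x_v=-\chi(\Sigma_v)$. Color $v$ black if $M_v$ meets $\partial M$, and white otherwise. Define
\begin{equation}\label{eq:W}
K(v,u)=\sum_{e\colon v\to u}\frac{1}{|p_e|\,x_vx_u},\qquad
k(v)=\begin{cases}\varepsilon_v/x_v^2& v\text{ white},\\ 0& v\text{ black}.\end{cases}
\end{equation}
Here $e$ runs over the boundary tori of $M_v$ that are glued to $M_u$, the number $p_e$ is the intersection number of the two fibers in $e$, and $\varepsilon_v$ is the Euler number of $M_v$ (see Section~\ref{sec:prelim}). The colored vertex set, the symmetric matrix $K$ and the function $k$ form the \emph{weighted graph} $\W(M)$. For a positive rational $c$, we write $c\W$ for the result of multiplying $K$ and $k$ by $c$, and we call $\W$ and $c\W$ \emph{proportional}.

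A \emph{covering} of weighted graphs $(V,K,k)\to(V',K',k')$ is a color-preserving surjection $\varphi\colon V\to V'$, together with positive rational \emph{weights} $\pi(v)$ that add up to $1$ on each fiber of $\varphi$, such that
\begin{equation}\label{eq:cover}
\sum_{u\in\varphi^{-1}(u')}K(v,u)\,\pi(u)=K'(\varphi(v),u'),\qquad k(v)\,\pi(v)=k'(\varphi(v))
\end{equation}
for all $v\in V$ and $u'\in V'$. The weights are not prescribed in advance. Nevertheless, we will see that every weighted graph $\W$ covers a unique minimal one, denoted $\Wm$.

\begin{thm}\label{thm:main}
Let $M$ and $N$ be standard graph manifolds.
\begin{enumerate}
\item Some finite covers of $M$ and $N$ are homeomorphic by an orientation-preserving map if and only if $\Wm(N)\cong c\,\Wm(M)$ for some $c>0$. For any such covers, $c$ is the degree over $N$ divided by the degree over $M$.
\item Every connected minimal weighted graph is proportional to the minimal graph of some standard graph manifold.
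\item The graph $\Wm(M)$ can be computed from $\W(M)$ in polynomial time.
\end{enumerate}
\end{thm}

Reversing the orientation replaces $k$ by $-k$. Thus the commensurability classes of graph manifolds correspond bijectively to the connected minimal weighted graphs, taken up to scaling and up to the sign of $k$.

For closed manifolds, Theorem~\ref{thm:main} also classifies the fundamental groups. When there is boundary, the group forgets some information about orientations. We account for this by doubling the white vertices, which gives a weighted graph $\W^\pm$ (Construction~\ref{cons:pm}).

\begin{thm}\label{thm:groups}
Let $M$ and $N$ be standard graph manifolds.
\begin{enumerate}
\item If $M$ is closed, then $\pi_1M$ and $\pi_1N$ are commensurable if and only if $M$ and $N$ are commensurable.
\item If both have boundary, then $\pi_1M$ and $\pi_1N$ are commensurable if and only if $\Wm^\pm(M)$ and $\Wm^\pm(N)$ are proportional.
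\end{enumerate}
\end{thm}

\subsection{Right-angled Coxeter groups with $\CFS$ defining graphs}

Commensurability classifications of right-angled Coxeter groups have been obtained for several hyperbolic families, notably by Crisp--Paoluzzi \cite{CP} and Dani--Stark--Thomas \cite{DST}. The groups studied in \cite{NT} are far from hyperbolic. Say that a graph $\Gamma$ satisfies the \emph{Standing Assumptions} if it is connected, planar and triangle-free, has at least five vertices, and has no separating vertex or edge. If such a graph is $\CFS$ (equivalently, the right-angled Coxeter group $G_\Gamma$ has at most quadratic divergence) and is not a join, then it has a \emph{visual decomposition tree}. Each vertex $v$ of this tree carries a color and an integer $w(v)\ge3$. By \cite{NT}, the colored tree up to bisimilarity is a complete quasi-isometry invariant.

The integers $w(v)$ supply exactly the information needed for commensurability. Let $\W(\Gamma)$ be this colored tree with $k=0$ and
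\[
K(v,u)=\frac1{(w(v)-2)(w(u)-2)}
\]
for adjacent vertices $v,u$, all other entries being zero.

\begin{thm}\label{thm:racg}
Let $\Gamma$ and $\Gamma'$ be $\CFS$, non-join graphs satisfying the Standing Assumptions. Then $G_\Gamma$ and $G_{\Gamma'}$ are commensurable if and only if $\Wm(\Gamma)$ and $\Wm(\Gamma')$ are proportional.
\end{thm}

Example~\ref{ex:stars} exhibits infinitely many commensurability classes within one quasi-isometry class of these groups.

\subsection{Manifolds with hyperbolic pieces}

Behrstock--Neumann \cite{BN12} extended their quasi-isometry classification to non-geometric manifolds without too many arithmetic pieces. They also obtained a commensurability theorem for certain manifolds all of whose pieces are non-arithmetic hyperbolic. We prove the following.

\begin{thm}\label{thm:mixed}
There is an algorithm that decides whether two triangulated non-geometric $3$--manifolds are commensurable, provided that the geometric decomposition of one of them has a piece that is not arithmetic hyperbolic.
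\end{thm}

Arithmetic pieces are allowed, and a single Seifert piece is enough to control all of them. We leave open the decision problem when every piece is arithmetic.

\subsection{Overview}

Section~\ref{sec:prelim} fixes notation and recalls two results on finite covers. In Section~\ref{sec:weighted} we construct minimal weighted graphs. The argument with stochastic matrices used there is inspired by the theory of fractional isomorphism of graphs \cite{RSU}. In Section~\ref{sec:blocks} we reduce commensurability of arbitrary non-geometric manifolds to linear gluing equations, following the strategy of Leighton's theorem \cite{Lei} as developed by Woodhouse \cite{Woo}. Theorems~\ref{thm:main}, \ref{thm:groups} and \ref{thm:racg} are proved in Section~\ref{sec:graph}, and Theorem~\ref{thm:mixed} in Section~\ref{sec:mixed}.

\section{Preliminaries}\label{sec:prelim}

In this section we set up notation for geometric decompositions and recall how to prescribe the boundary of a finite cover. A general reference is \cite{AFW}.

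\subsection{Standard manifolds}

Our $3$--manifolds are compact, connected, oriented and irreducible, with empty or toroidal boundary. Such a manifold is \emph{non-geometric} if it is not Seifert fibered, not hyperbolic, and not finitely covered by a torus bundle. Its \emph{geometric decomposition} cuts it along tori and Klein bottles into hyperbolic pieces and Seifert pieces with hyperbolic base orbifold. This decomposition is unique up to isotopy and lifts to the geometric decomposition of every finite cover. A \emph{graph manifold} is a non-geometric manifold with only Seifert pieces.

A non-geometric manifold is \emph{standard} if its decomposition uses only tori and every Seifert piece is a \emph{product piece} $\Sigma_v\times S^1$, with $\Sigma_v$ orientable of positive genus. Every non-geometric manifold has a standard finite cover (see \cite{AFW,KL,PW}), and finite covers of standard manifolds are standard.

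Let $M$ be standard, with pieces $M_v$. Each torus of the decomposition has two \emph{sides} $e$ and $\bar e$. We write $T_e$ for the torus and $H_e=H_{\bar e}=H_1(T_e;\ZZ)$. The notation $e\colon v\to u$ means that $e$ is the side in $M_v$ and $\bar e$ the side in $M_u$; we then say that $e$ is \emph{at} $v$. The side $e$ orients $T_e$ as part of $\partial M_v$.

For a product piece, orient $\Sigma_v$ and $S^1$ so that the product orientation is that of $M$. For $e$ at $v$, the boundary curve $s_e$ of $\Sigma_v$ and the fiber $h_e$ form a positive basis of $H_e$. If both sides of $T_e$ lie in product pieces, write
\begin{equation}\label{eq:pq}
h_{\bar e}=p_es_e+q_eh_e .
\end{equation}
Then $p_e=p_{\bar e}\neq0$. Reversing the fiber of one piece changes the sign of $p_e$ on the tori joining it to other pieces.

If $v$ is white and all its neighbors are products, its \emph{Euler number} is $\varepsilon_v=\sum_{e\text{ at }v}q_e/p_e$. It does not depend on the product structure or on the orientations of the fibers, and it changes sign with the orientation of $M$. We define $k(v)$ by \eqref{eq:W} for every product piece whose neighbors are all products. For a torus $e\colon v\to u$ between product pieces we put
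\[
\kappa(e)=\kappa(\bar e)=\frac1{|p_e|\,x_vx_u}.
\]

\subsection{Covers with prescribed boundary}

\begin{lem}[{\cite[Lemma 3.2]{Neu01}}]\label{lem:surface}
Let $\Sigma$ be a compact connected orientable surface of positive genus, and choose a partition of an integer $d\geq 1$ for each boundary circle. There is a connected $d$--fold cover of $\Sigma$ with these boundary degrees if and only if the total number of parts has the parity of $d\chi(\Sigma)$.
\end{lem}

\begin{lem}\label{lem:char}
Let $J$ be a piece of a standard manifold. There is $n_0$ such that, for every positive multiple $n$ of $n_0$, some finite cover of $J$ has the following property: each boundary torus is the cover with group $nH_1(T;\ZZ)$ of the torus $T\subset\partial J$ below it.
\end{lem}

\begin{proof}
For $J=\Sigma\times S^1$, apply Lemma~\ref{lem:surface} with $d=2n$ and the partitions $n+n$, and take the product with the $n$--fold cover of $S^1$. For hyperbolic $J$ we use a consequence of Wise's work \cite{Wis} (see \cite{PW}). It provides finite index subgroups $\Lambda_T\le\pi_1T$ such that any choice of finite index subgroups $\Lambda'_T\le\Lambda_T$ is induced, on all boundary tori, by a finite cover of $J$.
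\end{proof}

\section{Weighted graphs}\label{sec:weighted}

In this section we prove that minimal weighted graphs exist, are unique, and can be computed quickly.

\begin{defn}
A \emph{weighted graph} $\W=(V,K,k)$ consists of a finite set $V$ colored black and white, a symmetric $V\times V$ matrix $K$ of non-negative rationals with no zero row, and a function $k\colon V\to\QQ$ vanishing on black vertices. Vertices $v,u$ are \emph{adjacent} if $K(v,u)>0$. The graph is \emph{minimal} if every covering $\W\to\W'$ is a bijection.
\end{defn}

Coverings compose, with the weights multiplied, and a bijective covering is an isomorphism. We regard $k$ as a diagonal matrix. The second condition in \eqref{eq:cover} is then the first condition with $k$ in place of $K$.

\begin{defn}
A $V\times V$ matrix $R$ of non-negative rationals with row sums $1$ is \emph{admissible} for $\W$ if:
\begin{enumerate}
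\item its diagonal entries are positive;
\item $R(v,u)>0$ implies that $R(u,v)>0$ and that $u,v$ have the same color;
\item the matrices $RK$ and $Rk$ are symmetric.
\end{enumerate}
The \emph{classes} of $R$ are those of the equivalence relation generated by $R(v,u)>0$.
\end{defn}

\begin{lem}\label{lem:admissible}
The classes of an admissible matrix $R$ are the fibers of a covering, whose weights on each class form the stationary distribution of $R$. Conversely, the fibers of any covering are the classes of an admissible matrix.
\end{lem}

\begin{proof}
The matrix $R$ is block diagonal, with one primitive stochastic block for each class. By the Perron--Frobenius theorem, each block has a unique stationary distribution $\pi$, which is positive and rational. Moreover $R^n$ converges to the matrix $E$ with $E(v,u)=\pi(u)$ if $u,v$ are in the same class, and $E(v,u)=0$ otherwise.

From $RK=KR^{\top}$ we get $R^nK=K(R^n)^{\top}$, and hence $EK=KE^{\top}$. Let $C'$ be the class of $u$. The $(v,u)$ entry of $KE^{\top}$ is $\sum_{y\in C'}K(v,y)\pi(y)$, while that of $EK$ depends on $v$ only through its class $C$. Call the common value $K'(C,C')$. Averaging over $v\in C$ gives
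\[
K'(C,C')=\sum_{v\in C,\;y\in C'}\pi(v)K(v,y)\pi(y),
\]
so $K'$ is symmetric. In the same way $Ek=kE^{\top}$, which says that $k\pi$ is constant on each class. This proves \eqref{eq:cover}.

Conversely, given a covering $(\varphi,\pi)$, define $E$ as above from its fibers and weights. Then $(KE^{\top})(v,u)=K'(\varphi(v),\varphi(u))$ is symmetric, and likewise for $k$. So $E$ is admissible.
\end{proof}

The next proposition is the key step. It turns a common cover into a common quotient.

\begin{prop}\label{prop:confluent}
If $\W$ covers $\W_1$ and $\W_2$, then $\W_1$ and $\W_2$ cover a common weighted graph.
\end{prop}

\begin{proof}
Let $(\varphi_i,\pi_i)$ be the two coverings, with $\W_i=(V_i,K_i,k_i)$. For $v\in V_1$ and $w\in V_2$ put
\[
S_1(v,w)=\sum\pi_1(y),\qquad S_2(w,v)=\sum\pi_2(y),
\]
where both sums run over $y\in\varphi_1^{-1}(v)\cap\varphi_2^{-1}(w)$. The matrices $S_1,S_2$ have row sums $1$. The entries $S_1(v,w)$ and $S_2(w,v)$ are positive for the same pairs, and such pairs have the same color. By \eqref{eq:cover},
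\[
(S_1K_2)(v,w)=\sum_{y\in\varphi_1^{-1}(v)}\ \sum_{y'\in\varphi_2^{-1}(w)}\pi_1(y)K(y,y')\pi_2(y')=(S_2K_1)(w,v),
\]
and the same holds for $k$. Therefore
\[
R=\frac12\begin{pmatrix}I&S_1\\S_2&I\end{pmatrix}
\]
is admissible for the disjoint union $\W_1\sqcup\W_2$. By Lemma~\ref{lem:admissible}, this union covers some $\W'$, with stationary weights $\pi$.

For a class $C$, stationarity gives $\pi(C\cap V_1)=\frac12\pi(C\cap V_1)+\frac12\pi(C\cap V_2)$. So both halves of $C$ have mass $1/2$. Hence each $\W_i$ covers $2\W'$, with weights $2\pi$.
\end{proof}

\begin{cor}\label{cor:min}
Every weighted graph $\W$ covers a minimal weighted graph $\Wm$, which is unique up to isomorphism. If $\W$ covers $\W'$, then $\Wm\cong\Wm'$. Also $(c\W)_{\min}\cong c\,\Wm$.
\end{cor}

\begin{proof}
A quotient with the fewest vertices is minimal. Two minimal quotients cover a common graph by Proposition~\ref{prop:confluent}, so they are isomorphic. The other statements follow at once.
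\end{proof}

\begin{prop}\label{prop:algorithm}
The graph $\Wm$ can be computed from $\W$ in polynomial time.
\end{prop}

\begin{proof}
Let $\mathcal P_0$ be the polytope of non-negative matrices $R$ with row sums $1$ that vanish on pairs of different colors and make $RK$ and $Rk$ symmetric. Given $\mathcal P_i$, maximize each entry over $\mathcal P_i$. Obtain $\mathcal P_{i+1}$ by imposing $R(u,v)=0$ whenever the entry $(v,u)$ vanishes on all of $\mathcal P_i$. Each $\mathcal P_i$ contains every admissible matrix, including $I$, and the sequence stabilizes within $|V|^2$ steps.

At the last step, average the maximizers of all the entries. The result is an admissible matrix whose support contains that of every admissible matrix. By Lemma~\ref{lem:admissible}, its classes define a quotient with the fewest vertices. We have solved polynomially many linear programs and linear systems, each in polynomial time \cite{Sch}.
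\end{proof}

\section{Building common covers}\label{sec:blocks}

In this section $M$ and $N$ are standard manifolds, possibly with hyperbolic pieces. The letters $v,u,e$ refer to $M$, and the letters $w,z,g$ to $N$. A \emph{common cover} is a manifold with orientation-preserving finite coverings onto both. We first reduce the existence of a common cover to linear equations, and then describe the contribution of the product pieces.

\subsection{The gluing equations}

\begin{defn}
A \emph{label} is a triple $(e,g,L)$, where $e$ and $g$ are sides in $M$ and $N$ and $L\colon H_e\otimes\QQ\to H_g\otimes\QQ$ is an orientation-preserving isomorphism. Its \emph{reverse} is $(\bar e,\bar g,L)$.

A \emph{block} over $(v,w)$ is a connected manifold $B$ with orientation-preserving finite coverings $\alpha\colon B\to M_v$ and $\beta\colon B\to N_w$ such that $\alpha^{-1}(\partial M)=\beta^{-1}(\partial N)$. Every other boundary torus $t$ of $B$ lies over sides $e$ and $g$, and has the label $(e,g,\beta_*\alpha_*^{-1})$. We write $\mu_B(e,g,L)$ for the total degree over $T_e$ of the boundary tori with label $(e,g,L)$.
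\end{defn}

Determinants are taken in positive bases of $H_e$ and $H_g$. Thus a torus with label $(e,g,L)$ and degree $n$ over $T_e$ has degree $n\det L$ over $T_g$. A connected $d$--fold cover of $B$ is again a block, with function $d\mu_B$.

\begin{thm}\label{thm:gluing}
The manifolds $M$ and $N$ have a common cover if and only if there are blocks $B_1,\dots,B_r$, with $r\ge1$, and positive rationals $a_i$ such that $\mu=\sum a_i\mu_{B_i}$ satisfies
\begin{equation}\label{eq:gluing}
\mu(e,g,L)=\mu(\bar e,\bar g,L)\qquad\text{for every label.}
\end{equation}
\end{thm}

\begin{proof}
Let $P$ be a common cover. After an isotopy, the decompositions of $M$ and $N$ both lift to that of $P$. The pieces of $P$ are then blocks, and they satisfy \eqref{eq:gluing} with all $a_i=1$.

For the converse, choose $n$ so divisible that Lemma~\ref{lem:char} applies to every piece of $M$, and that $\alpha_*\pi_1t$ contains $nH_e$ for every boundary torus $t$ of every $B_i$ over every side $e$. Replace $B_i$ by a component of its fiber product over $M_v$ with the cover given by that lemma. This multiplies $\mu_{B_i}$ by a constant, which we absorb into $a_i$. Now every labeled torus has group exactly $nH_e$. Clear denominators and take $a_i$ copies of $B_i$. By \eqref{eq:gluing}, each label occurs on as many tori as its reverse, so we can pair these tori off.

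Two paired tori $t,t'$ are isomorphic covers of $T_e$. Glue them by an isomorphism of covers. Doing this for all pairs produces a finite cover $P\to M$, possibly disconnected.

The two resulting coverings $t\to T_g$ induce the same homomorphism $L\alpha_*$ on fundamental groups. They therefore differ by a homeomorphism of $t$ that acts trivially on $\pi_1t$, and hence is isotopic to the identity. Use the isotopy to modify $\beta$ in a collar on one side of $t$. After this modification the maps $\beta$ fit together to a covering $P\to N$. Any component of $P$ is a common cover.
\end{proof}

\subsection{Product blocks}

Let $M_v$ and $N_w$ be product pieces of the same color. A label $(e,g,L)$ with $e$ at $v$ and $g$ at $w$ has \emph{ratio} $\rho$ if $Lh_e=\rho h_g$. In that case we write
\[
Ls_e=\sigma(L)s_g+\tau(L)h_g,\qquad\text{so that}\quad\det L=\rho\,\sigma(L).
\]
Fix $\rho\in\QQ\setminus\{0\}$ and a rational $m>0$, and put
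\begin{equation}\label{eq:mprime}
m'=|\rho|\,m\,x_v/x_w .
\end{equation}
Consider the following conditions on a finitely supported function $\mu$, with non-negative rational values, on the labels of ratio $\rho$ at $(v,w)$:
\begin{enumerate}
\item[(B1)] $\sum_{g,L}\mu(e,g,L)=m$ for every side $e$ at $v$;
\item[(B2)] $\sum_{e,L}\mu(e,g,L)\det L=m'$ for every side $g$ at $w$;
\item[(B3)] if $v$ and $w$ are white, then $\sum_{e,g,L}\mu(e,g,L)\,\tau(L)=0$.
\end{enumerate}

\begin{lem}\label{lem:product}
Let $B$ be a block over $(v,w)$, of degree $m$ over $M_v$. Then all its labels have the same ratio $\rho$, its degree over $N_w$ is $m'$, and $\mu_B$ satisfies \textup{(B1)--(B3)}. Conversely, if $\mu$ satisfies \textup{(B1)--(B3)}, then a positive multiple of $\mu$ equals $\mu_B$ for some block $B$.
\end{lem}

\begin{proof}
The center of $\pi_1B$ is infinite cyclic. A generator maps to $f$ times the fiber of $M_v$ and to $f'$ times the fiber of $N_w$, so all labels have ratio $\rho=f'/f$. If $m''$ is the degree over $N_w$, then the Euler characteristic of $\pi_1B$ modulo its center is $-mx_v/|f|=-m''x_w/|f'|$. Hence $m''=m'$. Conditions (B1) and (B2) express the two degrees.

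Suppose that $v$ is white. The surface $\alpha^{-1}(\Sigma_v\times\{1\})$ meets a boundary torus of degree $n$ over $T_e$ in the class $\alpha_*^{-1}(ns_e)$. The sum of these classes vanishes in $H_1(B;\QQ)$. Applying $\beta$, followed by the projection $N_w\to S^1$, gives (B3).

For the converse we may assume $\rho>0$, by reversing both factors of $N_w$ if necessary. Suppose first that the pieces are black, with $b_v$ and $b_w$ boundary tori in $\partial M$ and $\partial N$. For each pair of such tori, add a label of ratio $\rho$ and determinant $m'b_w/(mb_v)$, on which $\mu$ takes the value $m/b_w$. Choose the numbers $\tau$ of these new labels so that the sum in (B3) vanishes. In either color, (B1) and (B2) now hold for all boundary tori, and $\sum\mu\tau=0$.

Choose $n\geq 1$ so that $n\rho$ and all $n\sigma(L)$ and $n\tau(L)$ are integers. Rescale $m$ and $\mu$ so that all the numbers $\nu=\mu/n^2$ are even integers. By (B1), (B2) and Lemma~\ref{lem:surface}, there are connected covers
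\[
\alpha_0\colon\Sigma'\to\Sigma_v,\qquad \beta_0\colon\Sigma''\to\Sigma_w
\]
of even degrees $m/n$ and $m'/(n\rho)$, with the following boundary. For each label, $\Sigma'$ has $\nu(e,g,L)$ circles of degree $n$ over $s_e$, and $\Sigma''$ has $\nu(e,g,L)$ circles of degree $n\sigma(L)$ over $s_g$.

The two surfaces have the same number of boundary circles and, by \eqref{eq:mprime}, the same Euler characteristic. We may therefore identify them, preserving orientations and labels. Since $\sum\nu\cdot n\tau=0$, there is a map $\psi\colon\Sigma'\to S^1$ of degree $n\tau(L)$ on each circle labeled $(e,g,L)$. Put $B=\Sigma'\times S^1$ and
\[
\alpha(y,\zeta)=(\alpha_0(y),\zeta^n),\qquad \beta(y,\zeta)=(\beta_0(y),\psi(y)\zeta^{n\rho}).
\]
Each boundary torus has degree $n^2$ over $M$ and carries the intended label. So $\mu_B=\mu$ on the original labels.
\end{proof}

Suppose that $e\colon v\to u$ and $g\colon w\to z$ join product pieces. A label $(e,g,L)$ with $Lh_e=\rho h_g$ and $Lh_{\bar e}=\rho'h_{\bar g}$ is determined by the pair $(\rho,\rho')$. From \eqref{eq:pq} we get
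\begin{equation}\label{eq:dettau}
\det L=\rho\rho'\,\frac{p_g}{p_e},\qquad \tau(L)=\frac{\rho'q_g-\rho q_e}{p_e}.
\end{equation}

\begin{lem}\label{lem:charge}
Suppose that $v$ and $w$ are white with only product neighbors, and that $\mu$ is supported on labels of this form and satisfies \textup{(B1)} and \textup{(B2)}. Then \textup{(B3)} is equivalent to $k(v)/m=k(w)/m'$.
\end{lem}

\begin{proof}
By \eqref{eq:dettau}, we have $\rho\,\tau(L)=(\det L)\,q_g/p_g-\rho^2q_e/p_e$. Summing and using \eqref{eq:mprime},
\[
\rho\sum\mu\tau=m'\varepsilon_w-\rho^2m\,\varepsilon_v=(m'x_w)^2\Bigl(\frac{k(w)}{m'}-\frac{k(v)}{m}\Bigr).\qedhere
\]
\end{proof}

\section{Graph manifolds and right-angled Coxeter groups}\label{sec:graph}

In this section we prove the three classification theorems, first for manifolds, then for their groups, and finally for right-angled Coxeter groups.

\subsection{Commensurability of graph manifolds}

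\begin{lem}\label{lem:covering}
Let $P\to M$ be an orientation-preserving covering of degree $D$ between standard graph manifolds. Then $\W(P)$ covers $D^{-1}\W(M)$.
\end{lem}

\begin{proof}
Let a piece $y$ of $P$ cover the piece $v$ of $M$ with degree $m_y$, and with degree $f_y$ on the fibers. We take $\pi(y)=m_y/D$. Colors are preserved. Let $t\colon y\to y'$ be a side over $e\colon v\to u$, of degree $n_t$. The two fibers generate a subgroup of index $|p_e|$ in $H_e$, so
\begin{equation}\label{eq:degrees}
x_y=\frac{m_yx_v}{f_y},\qquad |p_t|=\frac{|p_e|f_yf_{y'}}{n_t},\qquad\text{and hence}\qquad \kappa(t)\,m_{y'}=\kappa(e)\,\frac{n_t}{m_y}.
\end{equation}
For fixed $y$ and $e$, the degrees $n_t$ add up to $m_y$. Summing the last equation gives the first condition in \eqref{eq:cover}.

For the second condition, regard the piece $P_y$ as a block for the pair of manifolds $(P,M)$, with degrees $1$ and $m_y$. If it is white, Lemmas~\ref{lem:product} and \ref{lem:charge} give $k(y)=k(v)/m_y$.
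\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Suppose that $P$ is a common cover, of degrees $D_M$ and $D_N$. By Lemma~\ref{lem:covering} and Corollary~\ref{cor:min},
\[
D_M^{-1}\Wm(M)\cong\Wm(P)\cong D_N^{-1}\Wm(N).
\]
This proves necessity. It also identifies $c$, which is unique because $K\ne0$.

For sufficiency, we may assume that all $p_e$ and $p_g$ are positive. Indeed, the signs of the $p_e$ define a double cover of the dual graph of $M$. On a component of the corresponding cover of $M$, we orient the fibers oppositely in the two sheets, which makes all signs positive. By Lemma~\ref{lem:covering}, this only rescales the minimal graph. We do the same for $N$.

Let $\W(M)$ cover $\W'=(V',K',k')$ with weights $\pi_1$, and let $\W(N)$ cover $c\W'$ with weights $\pi_2$. For each pair $(v,w)$ lying over the same vertex $C\in V'$, put
\[
m(v,w)=\pi_2(w),\qquad \rho(v,w)=\frac{c\,\pi_1(v)\,x_w}{\pi_2(w)\,x_v}.
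\]
Then \eqref{eq:mprime} gives $m'(v,w)=c\,\pi_1(v)$. Let $e\colon v\to u$ and $g\colon w\to z$ be sides such that $u$ and $z$ lie over the same vertex $C'$. Note that $K'(C,C')>0$. Let $L$ be determined by the ratios $\rho(v,w)$ and $\rho(u,z)$, and set
\[
\mu(e,g,L)=\frac{\pi_2(w)\,\pi_2(z)\,\kappa(g)}{c\,K'(C,C')}.
\]
All other labels get the value $0$. The formula is unchanged when the label is reversed, so \eqref{eq:gluing} holds.

We check the conditions of Lemma~\ref{lem:product} at $(v,w)$. Fix $e$. The sum of $\pi_2(z)\kappa(g)$ over the sides $g\colon w\to z$ with $z$ over $C'$ is $cK'(C,C')$, and (B1) follows. By \eqref{eq:dettau},
\[
\mu(e,g,L)\det L=\frac{c\,\pi_1(v)\,\pi_1(u)\,\kappa(e)}{K'(C,C')},
\]
and summing over $e$ with $g$ fixed gives (B2) in the same way. Finally,
\[
\frac{k(v)}{m}=\frac{k'(C)}{\pi_1(v)\pi_2(w)}=\frac{k(w)}{m'},
\]
so (B3) holds by Lemma~\ref{lem:charge}. Thus $\mu$ is a positive rational combination of functions $\mu_B$, one for each pair $(v,w)$. Theorem~\ref{thm:gluing} provides a common cover.

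(2) Let $\W=(V,K,k)$ be connected. Choose an integer $d>0$ such that $dK$ has even integer entries and $dk$ has integer values, and then choose a large even integer $x$. For $v\in V$, let $\Sigma_v$ have Euler characteristic $-x$, with $dK(v,u)$ boundary circles assigned to each $u\in V$, and with two further circles if $v$ is black. Its genus is positive when $x$ is large.

Glue the pieces $\Sigma_v\times S^1$ along the assigned tori by
\[
h_{\bar e}=s_e+q_eh_e,\qquad s_{\bar e}=h_e-q_{\bar e}h_{\bar e}.
\]
These gluings reverse orientation and satisfy \eqref{eq:pq} with $p_e=1$, for arbitrary integers $q_e$ and $q_{\bar e}$. Choose the integers so that $\sum_{e\text{ at }v}q_e=dk(v)$. The resulting manifold has weighted graph $(d/x^2)\W$.

(3) This is Proposition~\ref{prop:algorithm}.
\end{proof}

\begin{exmp}
Let $M$ be closed, with two pieces glued along one torus with intersection number $p>0$. A covering onto a single vertex must have weights $1/2$ and $1/2$, so it exists only if $k(1)=k(2)$. Among such manifolds, the unordered pair
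\[
\Bigl\{\frac{k(1)}{K(1,2)},\ \frac{k(2)}{K(1,2)}\Bigr\}=\Bigl\{\frac{p\,\varepsilon_1x_2}{x_1},\ \frac{p\,\varepsilon_2x_1}{x_2}\Bigr\},
\]
up to a simultaneous change of sign, is therefore a complete commensurability invariant. Compare \cite{Neu97}.
\end{exmp}

\subsection{Commensurability of graph manifold groups}

\begin{cons}\label{cons:pm}
Given $\W=(V,K,k)$, keep the black vertices and replace each white vertex $v$ by two white vertices $v^+$ and $v^-$. For white $v,u$, black $b,b'$ and signs $\eta,\eta'$, set
\begin{gather*}
K^\pm(v^\eta,u^{\eta'})=2K(v,u)\,\delta_{\eta\eta'},\qquad K^\pm(b,v^\eta)=K(b,v),\\
K^\pm(b,b')=K(b,b'),\qquad k^\pm(v^\eta)=2\eta\,k(v).
\end{gather*}
This defines $\W^\pm$. A covering $\W\to\W'$ induces a covering $\W^\pm\to\W'^{\pm}$ with the same weights. If $k=0$, then $\W^\pm$ covers $\W$, with weight $1/2$ on each white vertex, and so $\Wm^\pm\cong\Wm$.
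\end{cons}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
(1) If the groups are commensurable, then $N$ is closed, by cohomological dimension. Closed Haken manifolds with isomorphic fundamental groups are homeomorphic \cite{Wal}. The converse is clear.

(2) Suppose that the groups are commensurable. By Lemma~\ref{lem:covering} and Construction~\ref{cons:pm}, we may pass to finite covers and assume that there is an isomorphism $\theta\colon\pi_1M\to\pi_1N$.

The elements with non-abelian centralizer are the identity and the powers of conjugates of fibers, and the centralizer of a nontrivial such power is the corresponding vertex group of the Bass--Serre tree (see \cite{AFW}). Two distinct vertices are adjacent exactly when their fibers commute, and the edge group is then the intersection of the vertex groups. So $\theta$ induces an isomorphism of the Bass--Serre trees and of the dual graphs.

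The number $-x_v$ is the Euler characteristic of the vertex group modulo its center. The number $|p_e|$ is the index in the edge group of the subgroup generated by the two fibers. A vertex is white exactly when the classes of the curves $s_e$, for $e$ at $v$, are linearly dependent in $H_1(\Sigma_v;\QQ)$. Hence $\theta$ preserves $K$ and the colors.

On a white piece, $\theta$ preserves the peripheral structure, so it is induced by a homeomorphism \cite{Wal}. This homeomorphism respects the slopes of the neighboring fibers. It therefore multiplies $k$ by its orientation sign $\eta_v$. Adjacent white pieces have the same sign, since the sign can be read off on the homology of the torus between them. Thus $v^\eta\mapsto\theta(v)^{\eta\eta_v}$ extends to an isomorphism $\W^\pm(M)\cong\W^\pm(N)$.

For the converse, it suffices by Theorem~\ref{thm:main} to find a standard graph manifold $M^\pm$ with $\W(M^\pm)=\frac12\W^\pm(M)$ whose fundamental group is isomorphic to a finite index subgroup of $\pi_1M$, and likewise for $N$. Choose a non-separating vertical torus inside each black piece, and take the double cover of $M$ dual to their union. It is connected over each black piece, and it has two disjoint sheets over the union of the white pieces.

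Reverse the orientation of the second sheet. Reglue each torus $e$ between a black piece and this sheet, using the reflection $(s_e,h_e)\mapsto(-s_e,h_e)$ on the black side. This gives an oriented manifold $M^\pm$, and \eqref{eq:W} shows that its weighted graph is $\frac12\W^\pm(M)$. In a black piece, loops representing the curves $s_e$ form part of a free basis of the group of the base surface, because that surface has a further boundary circle. So the reflections are induced by an automorphism of the vertex group that fixes the other incident edge groups. The regluing therefore does not change the fundamental group.
\end{proof}

\begin{rem}
The doubling is necessary. Take a black piece with two identical white neighbors of nonzero Euler number, each attached along its only boundary torus. Reflecting one neighbor as in the proof preserves the group, but changes the number of vertices of $\Wm$ from two to three. The two manifolds are thus homotopy equivalent and not commensurable.
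\end{rem}

\subsection{Right-angled Coxeter groups}

We recall what we need from \cite[Sections 3 and 4]{NT}. Let $\Gamma$ be as in Theorem~\ref{thm:racg}. The group $G_\Gamma$ splits over the visual decomposition tree, with vertex groups $G_v=U_v\times D_v$. Here $U_v$ is a free product of $w(v)$ groups of order two, and $D_v$ is infinite dihedral. The group of an edge $vu$ is $D_v\times D_u$, with $D_u\le U_v$ and $D_v\le U_u$.

The group $G_\Gamma$ acts properly and cocompactly on a contractible $3$--manifold $Y$. This manifold is a tree of pieces $F_v\times\mathbb R$, where $F_v$ is a thickened tree on which $U_v$ acts and $D_v$ acts on $\mathbb R$. The gluings exchange the two factors of each boundary plane. A vertex is black exactly when its pieces meet $\partial Y$, and all leaves are black.

\begin{proof}[Proof of Theorem~\ref{thm:racg}]
Choose a torsion-free subgroup $H\le G_\Gamma$, of finite index $D$, such that $P=Y/H$ is a standard graph manifold. It has boundary. In a white piece of $P$, the image of a slice $F_v\times\{\ast\}$ is a compact horizontal surface whose boundary curves are multiples of the neighboring fibers. So all Euler numbers vanish.

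For a piece $y$ over $v$, let $m_y$ be the index of its group in the corresponding conjugate of $G_v$, and let $f_y$ be the index of its fiber group in the conjugate of $D_v$. For a side $t\colon y\to y'$, let $n_t$ be the index of its group in the conjugate of the edge group. Since $\chi(U_v)=1-w(v)/2$, the equations \eqref{eq:degrees} hold with $x_v=(w(v)-2)/2$ and $p_e=1$.

Counting cosets, the $m_y$ over a fixed vertex add up to $D$, and the $n_t$ at $y$ over a fixed edge add up to $m_y$. As in Lemma~\ref{lem:covering}, it follows that $\W(P)$ covers $(4/D)\W(\Gamma)$. Since $k=0$, the graph $\Wm^\pm(P)$ is proportional to $\Wm(\Gamma)$. Now apply Theorem~\ref{thm:groups}(2).
\end{proof}

\begin{exmp}\label{ex:stars}
Start with the suspension of $w_0\ge3$ cyclically ordered points, and choose $r$ different pairs of consecutive points, where $1\le r<w_0$. Join $w_i-2\ge1$ new vertices to both points of the $i$th pair. The visual decomposition tree of the resulting graph is a star with all vertices black, and its leaves have integers $w_1,\dots,w_r$. By \cite{NT}, all the associated groups are quasi-isometric.

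Suppose that a covering identifies the center with a leaf. Then it identifies all vertices, and \eqref{eq:cover} forces all the $w_i$ to be equal. Conversely, if they are equal, then the star covers a single vertex. If the center is not identified with a leaf, then two leaves can be identified exactly when their integers agree. So two of these groups are commensurable if and only if their sets $\{w_1-2,\dots,w_r-2\}$ are proportional.
\end{exmp}

\section{Manifolds with hyperbolic pieces}\label{sec:mixed}

In this section we prove Theorem~\ref{thm:mixed} by reducing the gluing equations to a finite system. There are two sources of infinitely many blocks: arithmetic pieces, and product pieces whose ratio is unconstrained. We treat them in turn.

We use the following algorithmic facts (see \cite{Kup,GHH}). From a triangulation one can compute the geometric decomposition, the Seifert invariants, the gluing maps, and the hyperbolic structures with exact algebraic holonomy. One can list the covers of bounded degree, and the isometries between two cusped hyperbolic manifolds together with their action on boundary homology. Arithmeticity can be decided from the holonomy \cite{MR}.

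\subsection{Finitely many hyperbolic blocks}

Let $B$ be a block over hyperbolic pieces $(v,w)$. By Mostow--Prasad rigidity, we may realize $\pi_1M_v$ and $\pi_1N_w$ as lattices $\Lambda_v,\Lambda_w<\mathrm{PSL}_2(\mathbb C)$ that both contain $\pi_1B$. The group $\Lambda_v\cap\Lambda_w$ defines a block, the \emph{reduction} of $B$, and $\mu_B$ is a multiple of its function. Given a bound on the degree over $M_v$, volume bounds the degree over $N_w$, and we can list the functions of all possible reductions.

The next lemma holds whether or not the pieces are arithmetic. Compare the treatment of arithmetic pieces in \cite{BN12}.

\begin{lem}\label{lem:horoballs}
Given a side $e$ at $v$ and a number $C\ge1$, one can compute $d$ with the following property. If all labels $(e,g,L)$ of a block $B$ over this side satisfy $C^{-1}\le\det L\le C$, then the reduction of $B$ has degree at most $d$ over $M_v$.
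\end{lem}

\begin{proof}
The two lattices have the same parabolic points. At such a point $\xi$, let $O(\xi)$ and $O'(\xi)$ be the horoballs whose boundaries project to tori of area $1/2$ in $M_v$ and in $N_w$, respectively. The horoballs $O'(\xi)$ are pairwise disjoint, by Shimizu's lemma. If $\xi$ lies over a torus with label $(e,g,L)$, comparing areas shows that the two horospheres are at distance $\frac12|\log\det L|\le\frac12\log C$.

Fix three distinct parabolic points $\xi_1,\xi_2,\xi_3$ of $\Lambda_v$ over $e$, independently of $B$. For every $\gamma\in\Lambda_v$, the horoballs $O'(\gamma\xi_i)$ have pairwise distances at most a computable constant $r$.

The number of $\Lambda_w$--orbits of ordered triples of distinct horoballs $O'$ with pairwise distances at most $r$ has a computable bound $d$. To see this, place the first horoball at height $1$ in the upper half-space. The other two then have Euclidean diameters in $[\exp(-r),1]$, and their centers are at most $\exp(r/2)$ apart. The centers of all horoballs of this size are at least $\exp(-r)$ apart, and the stabilizer of $\infty$ is a known lattice of translations.

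Suppose that the triples $(\gamma\xi_i)$ and $(\gamma'\xi_i)$ lie in the same $\Lambda_w$--orbit. A M\"obius transformation is determined by the images of three points, so $\gamma'\gamma^{-1}\in\Lambda_v\cap\Lambda_w$. Hence $[\Lambda_v:\Lambda_v\cap\Lambda_w]\le d$.
\end{proof}

\begin{lem}\label{lem:seifertbound}
One can compute $C$ with the following property. In any common cover of $M$ and $N$, every torus between a product piece and a hyperbolic piece has a label with $C^{-1}\le\det L\le C$.
\end{lem}

\begin{proof}
Let the product piece be a block over $(v,w)$ with ratio $\rho$. Give each torus of $M$ or $N$ that joins a product piece to a hyperbolic piece the Euclidean metric of its cusp, scaled to area $1$. On these tori each $L$ is a similarity with $Lh_e=\rho h_g$, so
\[
\det L=\rho^2\,|h_g|^2/|h_e|^2 .
\]
Thus $\det L$ is within a computable factor of $\rho^2$.

Let $b_v$ and $b_w$ be the numbers of sides at $v$ and $w$ that face hyperbolic pieces. A torus of the block lies over such a side in $M$ exactly when it does so in $N$. Summing (B1) and (B2) over these sides gives
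\[
\sum\mu=b_vm,\qquad \sum\mu\det L=b_w|\rho|\,m\,x_v/x_w .
\]
So $\rho^2$ is within a computable factor of $|\rho|\,b_wx_v/(b_vx_w)$. This bounds $|\rho|$ from above and below, and hence also $\det L$.
\end{proof}

\begin{prop}\label{prop:finite}
Suppose that some piece of $M$ is not arithmetic hyperbolic. Then one can compute finitely many hyperbolic blocks $B_1,\dots,B_r$ such that, for every hyperbolic piece $B$ of every common cover, $\mu_B$ is a positive multiple of some $\mu_{B_i}$.
\end{prop}

\begin{proof}
We bound the degree of the reduction of a piece over a hyperbolic $M_v$. We use induction on the distance, in the dual graph of $M$, from $v$ to the set of product or non-arithmetic pieces.

Suppose that $M_v$ is non-arithmet. By Margulis's theorem (see \cite{MR}), the commensurator of $\Lambda_v$ is a lattice, and it contains $\Lambda_w$. Its covolume is at least an explicit universal constant $V_0>0$ \cite{Mey}. So $[\Lambda_v:\Lambda_v\cap\Lambda_w]\le\operatorname{vol}(N_w)/V_0$.

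Otherwise, choose $e\colon v\to u$ with $u$ closer to that set. In any common cover, the determinants of all labels over $e$ are bounded above and below by computable constants. This follows from Lemma~\ref{lem:seifertbound} if $u$ is a product, and from the induction hypothesis if $u$ is hyperbolic. Lemma~\ref{lem:horoballs} completes the induction.
\end{proof}

\subsection{A finite linear system}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
By enumerating covers, we may assume that $M$ and $N$ are standard and that $M$ has a piece that is not arithmetic hyperbolic. We treat the two orientations of $N$ separately, so we must decide whether there is a common cover. Let $B_1,\dots,B_r$ be given by Proposition~\ref{prop:finite}.

\emph{Step 1: the system.} Suppose that a finite set $\Omega(v,w)\subset\QQ\setminus\{0\}$ is given for each pair of product pieces of the same color. Call a label $(e,g,L)$ \emph{permitted} if it and its reverse both satisfy the following:
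\begin{itemize}
\item if $e$ is at a hyperbolic piece, then the label occurs in some $B_i$;
\item if $e$ is at a product piece $v$, then $g$ is at a product piece $w$ of the same color, and the label has a ratio in $\Omega(v,w)$.
\end{itemize}
There are finitely many permitted labels, since a label between product pieces is determined by its sides and its two ratios.

We introduce non-negative unknowns $a_i$, unknowns $m(v,w,\rho)$ for $\rho\in\Omega(v,w)$, and unknowns $\mu(e,g,L)$ for the permitted labels. We put $\mu=0$ on all other labels. The equations are:
\begin{itemize}
\item the gluing equations \eqref{eq:gluing};
\item $\mu(e,g,L)=\sum a_i\mu_{B_i}(e,g,L)$ whenever $e$ is at a hyperbolic piece;
\item (B1)--(B3) for each triple $(v,w,\rho)$, with $m'$ given by \eqref{eq:mprime}.
\end{itemize}
This system is linear and homogeneous, with rational coefficients. So it has a nonzero non-negative real solution if and only if it has a rational one. By Theorem~\ref{thm:gluing}, Lemma~\ref{lem:product} and Proposition~\ref{prop:finite}, a common cover exists if and only if such a solution exists for some choice of the sets $\Omega(v,w)$.

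\emph{Step 2: rigid pairs.} Call $(v,w)$ \emph{flexible} if all neighbors of $v$ and $w$ are products and $k(v)=k(w)=0$. Otherwise call it \emph{rigid}. Suppose that $(v,w)$ is rigid and $m(v,w,\rho)>0$ in some solution.

If $v$ or $w$ has a hyperbolic neighbor, then (B1) or (B2) shows that $\rho$ is the ratio of the reverse of a label of some $B_i$. If not, then both are white. Lemma~\ref{lem:charge} then shows that $k(v)$ and $k(w)$ are both nonzero and that
\[
|\rho|=\frac{x_wk(w)}{x_vk(v)}.
\]
So for rigid pairs we may fix computable finite sets $\Omega(v,w)$ once and for all. For flexible pairs, (B3) is either vacuous or a consequence of (B1) and (B2), by Lemma~\ref{lem:charge}.

\emph{Step 3: flexible pairs.} For $0<\delta<1$, let $\mathcal S(\delta)$ be the system in which $\Omega(v,w)=\{\pm\delta,\pm\delta^{-1}\}$ for all flexible pairs. We claim that a nonzero non-negative solution for any choice of the sets $\Omega(v,w)$ yields one of $\mathcal S(\delta)$, provided that $\delta\le|\rho|\le\delta^{-1}$ for all the ratios $\rho$ chosen at flexible pairs.

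At a flexible pair, let $\lambda_\rho$ be the probability measure with mean $\rho$ on the two points of $\{\pm\delta,\pm\delta^{-1}\}$ that have the sign of $\rho$. At a rigid pair, let $\lambda_\rho$ be the point mass at $\rho$. Redistribute $m(v,w,\rho)$ among the new ratios according to $\lambda_\rho$. Redistribute the value of $\mu$ on a label between product pieces, with ratios $(\rho,\rho')$, according to $\lambda_\rho\times\lambda_{\rho'}$. Leave the other unknowns unchanged.

This preserves \eqref{eq:gluing}, (B1) and the equations at hyperbolic pieces. At a rigid pair, $\rho$ does not change, and by \eqref{eq:dettau} both $\det L$ and $\tau(L)$ are affine functions of the neighboring ratio $\rho'$. So (B2) and (B3) are preserved there. At a flexible pair, dividing (B2) by $|\rho|$ turns it into
\[
\sum_{e,L}\mu(e,g,L)\,|\rho'|\,|p_g/p_e|=m\,x_v/x_w .
\]
This equation does not involve $\rho$, and it is affine in $\rho'$ when the sign of $\rho'$ is fixed. So it is preserved too, which proves the claim.

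\emph{Step 4: the decision.} Index the labels between product pieces by their sides and ratios. Then the unknowns of $\mathcal S(\delta)$ do not depend on $\delta$, and by \eqref{eq:dettau} its coefficients are Laurent polynomials in $\delta$ with computable rational coefficients. So $\mathcal S(\delta)$ makes sense for real $\delta$, and Step~3 turns a solution for a real $\delta$ into a solution for any smaller rational $\delta$.

We conclude that $M$ and $N$ have a common cover if and only if $\mathcal S(\delta)$ has a nonzero non-negative real solution for some real $\delta\in(0,1)$. This is a first-order sentence about the ordered field of real numbers, so it is decidable by Tarski's theorem \cite{Tar}.
\end{proof}

\begin{rem}
If all pieces are arithmetic hyperbolic, Theorem~\ref{thm:gluing} still characterizes commensurability. However, the induction in Proposition~\ref{prop:finite} then has no starting point, and we do not know how to bound the blocks that are needed.
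\end{rem}

\end{document}
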